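\documentclass{article}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{theorem}
\usepackage[all]{xy}
\usepackage{enumitem}
\usepackage{hyperref}

\newenvironment{items}
{\begin{enumerate}[topsep=3pt, itemsep=3pt, parsep=0pt, label=(\roman*)]}
{\end{enumerate}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theorembodyfont{\upshape}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}{\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sZ}{{\mathscr Z}}
\newcommand{\sW}{{\mathscr W}}
\newcommand{\BB}{{\mathfrak B}}
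\newcommand{\FF}{{\mathfrak F}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\Mbar}{\overline{\mathscr M}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hol}{\mathop{\rm Hol}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}

\title{Derived Moduli Spaces of Stable Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove that the functor of pseudo-holomorphic maps from a family of nodal curves to an almost complex manifold is represented by a quasi-smooth derived manifold. It follows that the Gromov compactification is a derived orbifold characterized by a universal property. For this the differentiable structure at a node $xy=t$ has to be enlarged, and we show that it suffices to adjoin $t\log|x|$ and $t\log|y|$.

The analytic input is an inverse function theorem, by which glued curves depend differentiably, to every order, on $t$ and $t\log|t|$. The logarithm cannot be avoided: its first coefficient is governed by the Nijenhuis tensor.
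\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

\subsubsection*{The moduli problem}

This paper treats the example for which much of derived differential geometry was built: the compactified moduli space of pseudo-holomorphic curves. Several theories of derived manifolds are available; see \cite{Spi,BN,Joy,St1}. That of Behrend, Liao and Xu \cite{BLX} is based on bundles of curved $L_\infty[1]$-algebras, and Carchedi \cite{Car} showed that it is equivalent to the theory based on $C^\infty$-rings. In amplitude one its objects are sections of vector bundles, that is, Kuranishi charts. The introduction of \cite{BLX} asks how the resulting derived orbifolds are related to the Kuranishi spaces of symplectic geometry.

A Kuranishi structure on the space of stable maps is assembled from many choices \cite{FO}. One would prefer, as Joyce has proposed, to write down a moduli functor and prove that it is representable. For smooth curves, and more generally for elliptic equations on the fibers of a proper submersion, this was done by Pardon \cite{Par} and Steffens \cite{St2}. For degenerating domains, Pardon has outlined an approach through derived log smooth manifolds, which he is developing in a book manuscript. We prove representability for nodal curves by a different route, which also determines the regularity of the moduli space at the nodal curves.

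The ordinary notion of a smooth family is too restrictive here. Give $\cc^3$ the almost complex structure whose $(1,0)$-forms are $du_1$, $du_2$ and $du_3-\bar u_1\,d\bar u_2$. Then
$$u=(x,\ y,\ -2\bar t\log|x|)$$
is pseudo-holomorphic on the curve $xy=t$. The mean values of $u_3$ on the circles $|x|=1$ and $|y|=1$ differ by $2\bar t\log|t|$, and adding a holomorphic function to $u_3$ does not change this difference.

We show that this is the only phenomenon of its kind. Call a function on a family of nodal curves {\em $\ell$-smooth} if, for every $k$, it is locally a $C^k$ function of the ordinary coordinates and of
$$t\log|t|\,,\qquad t\log|x|\,,\qquad t\log|y|\,,$$
where $xy=t$ runs over the local equations of the nodes. Call the family {\em logarithmic} if the functions $t\log|t|$ are smooth on its base. Such a family can be pulled back to a derived manifold $\sS$. A $J$-holomorphic map over $\sS$ is then an $\ell$-smooth map $u$ together with a null-homotopy of $\dbar_Ju$ (Definition~\ref{def:hol}). We prove:

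\begin{trivlist}
\item {\bf Theorem A} {\it Let $(X,J)$ be an almost complex manifold, and $C\to T$ a logarithmic family of nodal curves over a manifold. The functor of $J$-holomorphic maps from the fibers of $C$ to $X$ is represented by a quasi-smooth derived manifold over $T$. Its formation commutes with arbitrary base change.}
\end{trivlist}

The universal nodal curve becomes logarithmic if we measure the gluing parameters by the exponential profile of Hofer--Wysocki--Zehnder \cite{HWZ}. With this convention, fixed once and for all, we obtain a derived stack $\Mbar_{g,n}(X,J,\beta)$ of stable maps.

\begin{trivlist}
\item {\bf Theorem B} {\it The stack $\Mbar_{g,n}(X,J,\beta)$ has an \'etale cover by quasi-smooth derived manifolds of virtual dimension $(\dim X-6)(1-g)+2n+2c_1(\beta)$. If $X$ is closed and $J$ is tamed by a symplectic form, it is a compact derived orbifold, whose underlying space is the Gromov compactification.}
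\end{trivlist}

No obstruction spaces, cutoff functions or gluing maps enter the definition of this orbifold. Finite-dimensional reductions appear afterwards as its charts, so their coordinate changes and all higher compatibilities exist automatically.

\subsubsection*{Regularity of gluing}

Both theorems rest on a result about the versal family with its ordinary differentiable structure.

\begin{trivlist}
\item {\bf Theorem C} {\it Let $u_0$ be a $J$-holomorphic map from a nodal curve to $X$, and let $B$ be the base of a versal deformation of the curve.
\begin{items}
\item There is a Kuranishi chart $\kappa:V\to\rr^r$ at $u_0$, with $V$ open in $B\times\rr^m$, such that $\kappa$ and the family of maps parametrized by $V$ are $\ell$-smooth. The charts in Theorem~A are pullbacks of this chart.
\item Suppose that the Nijenhuis tensor is non-zero on the tangent vectors of the two branches of $u_0$ at a node. Then $J$-holomorphic smoothings of this node with gluing parameter $t\to0$ differ from $u_0$, on a fixed compact set away from the node, by at least a constant times $\bigl|t\log|t|\bigr|$.
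\end{items}}
\end{trivlist}

The earlier results known to us control the leading order. Exponential decay estimates bound the derivatives $(t\del_t)^j\kappa$, $j\geq1$, by a positive power of $|t|$ \cite{FOOO}, and related function spaces are used in \cite{HWZ,Pk}. Other approaches keep only the differentiability along the fibers over $B$ \cite{Swa,AMS}. Part (i) gives an expansion to all orders, and part (ii) shows that the logarithm is needed.

We prove (i) by solving the Cauchy--Riemann equation on all the annuli $xy=t$ at once. This takes a single application of the implicit function theorem, in a Banach algebra of functions of $(x,y)$ constructed in Appendix~\ref{app}. Its elements have finite polyhomogeneous expansions, in the sense of Melrose \cite{Mel}. The annuli are then attached to the rest of the curve through their boundary values, as Robbin--Ruan--Salamon \cite{RRS} do for integrable $J$. The principle that derived representability follows from an inverse function theorem with ordinary parameters comes from \cite{Par,St2}.

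\subsection*{Notations and conventions}

A derived manifold is a second countable Hausdorff space with a sheaf of derived $C^\infty$-rings, locally given by a bundle of curved $L_\infty[1]$-algebras as in \cite{BLX}. Derived manifolds form an $\infty$-category with finite limits \cite{Car,St1}. For a smooth map $\kappa:V\to\rr^r$, the homotopy fibered product $V\times_{\rr^r}0$ is denoted by $\sZ(\kappa)$. {\em Quasi-smooth} means locally of this form. We use the inverse function theorem of \cite{BLX,Car}: a morphism inducing a quasi-isomorphism of tangent complexes at a point is an equivalence near that point.

A derived stack is a sheaf of spaces on derived manifolds. A derived orbifold is a derived stack with an \'etale cover by derived manifolds, whose underlying topological stack has proper diagonal. Our topological spaces have locally finite covering dimension, so equivalences of sheaves are detected on stalks.

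Nodal curves are compact and without boundary. Throughout, $(X,J)$ is a smooth almost complex manifold of real dimension $2d$. We use elliptic regularity and the Riemann--Roch theorem for Cauchy--Riemann operators as in \cite[Appendices B, C]{MS}. We also use that uniform convergence of $J$-holomorphic maps implies smooth convergence in the interior \cite{Sik}.

\section{The moduli functor}

\subsection{Logarithmic families}

A {\em versal family} is a holomorphic family of nodal curves $\sC\to B$ over a complex manifold which is versal at every point. Its total space is a manifold. Near a node it has the form $xy=t$, where the {\em gluing parameter} $t$ is a function on $B$. The functions $x,y,t$ are unique up to units and the exchange of $x$ and $y$.

A {\em smooth family} $C\to P$ over a manifold is a smooth map from $P$ to the moduli stack of nodal curves. Locally it is the pullback of a versal family along a smooth map $P\to B$. At a node we put
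$$\lambda=t\log|t|\,,\qquad \ell_1=t\log|x|\,,\qquad \ell_2=t\log|y|\,,$$
extended by zero where $t=0$.

\begin{defn}
Let $z$ be a point of the fiber $C_p$. A function is {\bf of class $C^k_\ell$ at $z$} if, near $z$, it is a $C^k$ function of finitely many of the following:
\begin{items}
\item smooth functions on $P$ or on $\sC$,
\item the functions $\lambda$ of the nodes of $C_p$,
\item the functions $\ell_1,\ell_2$, if $z$ is a node.
\end{items}
It is {\bf $\ell$-smooth} if it is of class $C^k_\ell$ at every point, for every $k$. The same terms apply to functions on $P$. The family is {\bf logarithmic} if all the functions $\lambda$ are smooth on $P$.
\end{defn}

These notions do not depend on the coordinates, since $ct\log|c'x|=c\ell_1+ct\log|c'|$ for units $c,c'$. On a logarithmic family, $\ell$-smooth means smooth, except at the nodes themselves.

The vector field
$$D=x\del_x-y\del_y$$
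is tangent to the fibers, and the fiberwise Dolbeault operator is $\dbar f=(\bar Df)\,d\bar x/\bar x$, where $d\bar x/\bar x=-d\bar y/\bar y$. We have $\bar D\ell_1=-\bar D\ell_2=t/2$ and $\bar D\bar\ell_1=-\bar D\bar\ell_2=\bar x\bar y/2$. Hence the $C^k_\ell$-module generated by the forms $\dbar f$, with $f$ of class $C^{k+1}_\ell$, consists near a node of the forms
\begin{equation}\label{forms}
(\bar xf_1+\bar yf_2+tf_3)\,d\bar x/\bar x\,,\qquad f_i\text{ of class }C^k_\ell\,.
\end{equation}
A fiberwise $(0,1)$-form is {\bf $\ell$-smooth} if it lies in this module at every point, for every $k$. If $u:C\to X$ is $\ell$-smooth, then $\dbar_Ju$ is an $\ell$-smooth form with values in $u^\ast TX$.

\subsection{Families over a derived manifold}

Fix a logarithmic family $C\to T$. On each $C\times\rr^j$ we have the sheaf $\sY$ of $\ell$-smooth maps $u$ to $X$, and the sheaf $\sE$ of pairs $(u,\eta)$, with $\eta$ an $\ell$-smooth $u^\ast TX$-valued $(0,1)$-form. These sheaves are functorial for smooth maps over $T$ between open subsets of the manifolds $T\times\rr^j$.

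Any such system of sheaves $\sF$ extends to derived manifolds $\sS$ over $T$ by left Kan extension. Let $C_\sS$ be the topological space $C\times_T\sS$. We define $\sF_\sS$ as the sheaf of spaces on $C_\sS$ associated with the presheaf
$$W\longmapsto\mathop{\rm colim}\sF(W')\,.$$
The colimit runs over all morphisms over $T$ from the image of $W$ in $\sS$ to some $T\times\rr^j$, together with an open set $W'\subset C\times\rr^j$ into which $W$ is carried.

To compute this sheaf, fix a point $p\in\sS$ with image $o\in T$. Let $\mathbf G$ be the category of germs of the manifolds $T\times\rr^j$ at $(o,0)$, with smooth maps over $T$. For a presheaf $F$ on $\mathbf G$, put
$$\Theta F=\mathop{\rm colim}_{(\sS,p)\to U}F(U)\,,$$
where the colimit runs over germs of morphisms to objects $U$ of $\mathbf G$. The index category has finite products, so the colimit is sifted and {\em $\Theta$ preserves finite products}. By the Yoneda lemma, $\Theta$ sends the presheaf represented by $U$ to the space of germs $(\sS,p)\to U$.

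\begin{lem}\label{stalk}
The restriction of $\sF_\sS$ to the fiber $C_o$ over $p$ is the colimit, over the same index category, of the restrictions of $\sF$ to $C_o\times0\subset C\times\rr^j$.
\end{lem}
\begin{pf}
There is a natural map from the colimit to the restriction, and we compare stalks at $z\in C_o$. Both stalks preserve colimits of presheaves $\sF$. So we may assume that $\sF$ is represented by an open set $W'\subset C\times\rr^j$. Then both stalks are the space of germs of morphisms $(\sS,p)\to T\times\rr^j$ over $T$ which carry $z$ into $W'$.
\end{pf}

In particular, the extension preserves finite products. The $\ell$-smooth functions therefore extend to a sheaf of derived $C^\infty$-rings on $C_\sS$, the forms extend to a module over it, and $\sY_\sS$ is the sheaf of morphisms from $C_\sS$ to $X$. Away from the nodes, $C_\sS$ is the usual fibered product of derived manifolds.

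\begin{defn}\label{def:hol}
The {\bf moduli functor} is the derived stack over $T$ given by
$$\Hol_T(C,X)(\sS)=\Gamma\bigl(C_\sS,\ \sY_\sS\times_{\sE_\sS}\sY_\sS\bigr)\,,$$
where the two maps $\sY\to\sE$ are $u\mapsto(u,\dbar_Ju)$ and $u\mapsto(u,0)$.
\end{defn}

If there are no nodes, this is the functor studied in \cite{Par,St2}.

\begin{ex}\label{point}
Let $V\subset T\times\rr^m$ be open, and $\kappa:V\to\rr^r$ smooth. Let $u$ be an $\ell$-smooth map on $C\times_TV$ satisfying $\dbar_Ju=\sum\kappa_ie_i$, for given $\ell$-smooth forms $e_i$. The pair $(u,\sum v_ie_i)$ is a section of $\sE$ over $V\times\rr^r$. It restricts to $(u,\dbar_Ju)$ on the graph of $\kappa$, and to $(u,0)$ on $V\times0$. Taking fibered products gives a morphism $\sZ(\kappa)\to\Hol_T(C,X)$.
\end{ex}

\subsection{Germs of the moduli functor}\label{sec:germs}

Let $\tilde u:C\to X$ be $\ell$-smooth, and choose a $J$-linear connection on $X$. The exponential map identifies maps near $\tilde u$ with small sections $\xi$ of $\tilde u^\ast TX$. By parallel transport, $\dbar_J$ becomes an operator $\Phi$ from such sections to forms with values in $\tilde u^\ast TX$.

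Let $u_0=\exp\xi_0$ be a $J$-holomorphic map on $C_o$. Define presheaves $Y$ and $G$ on $\mathbf G$ as follows. Their values at the germ of $T\times\rr^j$ consist of germs along $C_o\times0$ in $C\times\rr^j$:
\begin{align*}
Y&=\{\text{$\ell$-smooth sections of $\tilde u^\ast TX$ equal to $\xi_0$ on $C_o\times0$}\}\,,\\
G&=\{\text{$\ell$-smooth $\tilde u^\ast TX$-valued forms equal to $0$ on $C_o\times0$}\}\,.
\end{align*}
Restriction to the fiber assigns to every germ $(\sS,p)\to\Hol_T(C,X)$ an ordinary $J$-holomorphic map on $C_o$, its {\em underlying map}.

\begin{prop}\label{germs}
The space of germs $(\sS,p)\to\Hol_T(C,X)$ over $T$ with underlying map $u_0$ is the homotopy fiber of $\Theta\Phi:\Theta Y\to\Theta G$ over $0$.
\end{prop}
\begin{pf}
Since $C_\sS\to\sS$ is proper, germs at $p$ are sections over $C_o$ \cite[Corollary~7.3.1.18]{Lur}. By Lemma~\ref{stalk} and the universality of colimits, the part of $\sY_\sS|_{C_o}$ lying over $u_0$ is a sifted colimit of sheaves on $C_o$ whose global sections are the values of $Y$. The part of $\sE_\sS|_{C_o}$ lying over $(u_0,0)$ is related in the same way to $Y\times G$.

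Subtract a fixed extension of $\xi_0$; near a node one can take $\xi_0(x,0)+\xi_0(0,y)-\xi_0(0,0)$. Both diagrams then become diagrams of fine sheaves of vector spaces. Their sifted colimits can be computed in the derived category of $C_o$. There $R\Gamma$ commutes with colimits, as $C_o$ is compact, and it equals $\Gamma$ on fine sheaves. So the spaces of sections are $\Theta Y$ and $\Theta Y\times\Theta G$. The fibered product $\Theta Y\times_{\Theta Y\times\Theta G}\Theta Y$ is the stated homotopy fiber.
\end{pf}

\section{Inverse function theorem}

\subsection{The inverse function theorem for nodal families}

In this section $C\to P$ is any smooth family, not necessarily logarithmic. Let $\nu$ be an $\ell$-smooth $TX$-valued $(0,1)$-form on the family $C\times X\times\rr^r\to P\times X\times\rr^r$. Let $z_1,\ldots,z_l$ be smooth sections of $C$ avoiding the nodes, and let $c:P\times X^l\times\rr^r\to\rr^m$ be smooth. We study the equations
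\begin{equation}\label{problem}
\dbar_Ju=\nu(\,\cdot\,,u,v)\,,\qquad c\bigl(p,u(z_1),\ldots,u(z_l),v\bigr)=0\,,
\end{equation}
for $v\in\rr^r$ and a continuous map $u:C_p\to X$ which is smooth on the normalization. A solution is {\em nondegenerate} if the linearization
$$W^{1,4}(C_p,u^\ast TX)\oplus\rr^r\longrightarrow L^4(C_p,\Lambda^{0,1}\otimes u^\ast TX)\oplus\rr^m$$
is bijective. These Sobolev spaces are taken on the normalization, with sections required to agree at the nodes. In contrast, we measure $C^1$-distances with a metric on the fibers which equals $|dx/x|$ near the nodes.

\begin{thm}\label{ift}
Let $(u_0,v_0)$ be a nondegenerate solution over $p_0$, and $\tilde u$ an $\ell$-smooth extension of $u_0$. For every small $\epsilon>0$ and all $p$ in some neighborhood of $p_0$, there is exactly one solution over $p$ within $C^1$-distance $\epsilon$ of $(\tilde u,v_0)$. These solutions are nondegenerate, and they form an $\ell$-smooth family.
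\end{thm}

It is enough that $\nu$ and $c$ be defined near the given solution.

\subsection{The equation on a neck}\label{sec:neck}

Let
$$N=\{(x,y):\ |x|\leq1,\ |y|\leq1,\ |xy|<e^{-4}\}\,,\qquad\rho=|x|+|y|\,,$$
and let $N_t\subset N$ be the curve $xy=t$, with the metric $|dx/x|$. Thus $N_t$ is a flat cylinder of length $-\log|t|$, or a pair of half cylinders if $t=0$. H\"older norms on $N_t$ refer to this metric.

Let $H$ be the space of functions $h=h_1(x)+h_2(y)$, where $h_1,h_2$ are holomorphic on the unit disc, of class $C^{3/2}$ up to the boundary, and $h_2(0)=0$. For a function $u$ on $\del N_t$, define $\Pi u\in H$ by keeping the Fourier modes $x^j$, $j\geq0$, on the circle $|x|=1$, and the modes $y^j$, $j\geq1$, on the circle $|y|=1$. Then $\Pi h=h$ for every $t$. We use the same notation for $\cc^d$-valued functions.

Choose complex coordinates on $X$ for which $J$ is standard at the origin. The $(1,0)$-forms are then spanned by the components of $du-A(u)\,d\bar u$, for a smooth matrix function $A$ with $A(0)=0$. By (\ref{forms}), the first equation of (\ref{problem}), with a boundary condition added, takes the form
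\begin{equation}\label{neck}
\bar Du=A(u)\bar D\bar u+\bar xf_1+\bar yf_2+tf_3\,,\qquad \Pi u=h\,.
\end{equation}
Here $f=(f_1,f_2,f_3)$ is a function of $(q,x,y,\ell_1,\ell_2,u)$, and $q$ is a finite-dimensional parameter. We assume that $A$ and $f$ have been cut off so as to be supported in fixed balls.

Solutions on $N_t$ are understood to be continuous, with $\rho^{-1/2}du$ bounded in $C^{1/2}$. At the node of $N_0$ this bound holds for maps which are $C^2$ on the two branches.

\begin{prop}\label{prop:neck}
For every $k\geq2$ there are $k'$ and $\epsilon,\epsilon'>0$ with the following property. If $\|h\|+\|f\|_{C^{k'}}<\epsilon$, then (\ref{neck}) has a solution $u(h,q)$ on $N$ such that:
\begin{items}
\item the functions $u$, $Du$ and $\bar Du$ are continuous in $(h,q,x,y)$;
\item on $|x|,|y|<e^{-2}$, the solution is a $C^k$ function of $(h,q,x,y,\ell_1,\ell_2)$;
\item its restriction to $\del N_t$ is a $C^k$ function of $(h,q,t,\lambda)$, with values in $C^{3/2}(S^1\sqcup S^1)$;
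\item on each $N_t$, it is the only solution of $C^1$-norm less than $\epsilon'$, and the linearization of (\ref{neck}) at this solution is injective.
\end{items}
\end{prop}
\begin{pf}
We use the Banach spaces $\FF\subset\BB$ and $\GG$ of Appendix~\ref{app}, with $K=2k+2$. The operator $u\mapsto\bar D\bar u$ is bounded from $\FF$ to $\GG$. The functions $x,y,\ell_1,\ell_2$ belong to $\BB$, and $\bar x,\bar y,t$ belong to $\GG$. By Lemmas~\ref{algebra} and~\ref{calculus}, the right side of the differential equation in (\ref{neck}) is therefore a $C^k$ function $n(u,q,f)$ with values in $\GG^d$, for $u\in\FF^d$ and $f\in C^{k'}$, provided that $k'$ is large. Since $A(0)=0$, both $n$ and its derivative in $u$ vanish at $u=0$, $f=0$.

Let $S:\GG\to\FF$ be the operator of Proposition~\ref{inverse}. The implicit function theorem solves
$$u=h+S\,n(u,q,f)$$
by a $C^k$ map $(h,q)\mapsto u(h,q)$ into a small ball of $\FF^d$. This is a solution of (\ref{neck}), and (i)--(iii) follow from Lemma~\ref{embed}.

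For (iv), let $u'$ be another solution on $N_t$, and $w=u'-u$. Then $\Pi w=0$, and $\bar Dw$ is the sum of $A(u')\bar D\bar w$, of $(A(u')-A(u))\bar D\bar u$, and of the difference of the two terms involving $f$. The functions $\bar x,\bar y,t$ are $O(\rho)$. So, with the norm $\|\cdot\|_t$ of Lemma~\ref{fiber},
$$\|w\|_t\leq c\,\|\rho^{-1/2}\bar Dw\|_{C^{1/2}}\leq c'\bigl(\|u'\|_{C^1}+\|u\|_\FF+\|f\|_{C^2}\bigr)\|w\|_t\,,$$
with constants independent of $t$. Hence $w=0$ if $\epsilon$ and $\epsilon'$ are small. The same estimate applies to the linearized equation.
\end{pf}

\subsection{Proof of Theorem~\ref{ift}}

Fix $k\geq2$. We first replace the necks by boundary conditions on the rest of the curve.

\paragraph{Step 1. The reduced equation.}
Center the target coordinates at the image of each node of $C_{p_0}$. Substitute $(\delta x,\delta y)$ for $(x,y)$, which replaces $\ell_i$ by $\delta^2(\ell_i+t\log\delta)$. As $\delta\to0$, the map $u_0|_{N_0}$ tends to zero with all derivatives. The function $f$ in (\ref{neck}) tends to zero in $C^{k'}$, because of the factors $\bar x,\bar y,t$. So Proposition~\ref{prop:neck} applies to all sufficiently small necks. The parameter $q$ consists of $p$, $v$ and the collection $\boldsymbol\lambda$ of the functions $\lambda$ of all nodes of $C_{p_0}$. We take the necks disjoint from the $z_i$.

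The complement of the necks is a smooth family of compact surfaces with boundary. Trivialize it as $\Sigma\times P$ near $p_0$, compatibly with the coordinates $x$ and $y$ near the boundary. For $u\in C^{3/2}(\Sigma,X)$ near $u_0$, impose (\ref{problem}) on $\Sigma$. At each neck, impose also that the Fourier modes of $u$ discarded by $\Pi$ equal those of the neck solution $u(\Pi u,q)$.

By Proposition~\ref{prop:neck}~(iii), this is a $C^k$ equation between Banach spaces, with parameters $(p,\boldsymbol\lambda)$. Here we treat $\boldsymbol\lambda$ as an independent variable. When $\boldsymbol\lambda$ has its actual value, a solution of the reduced equation fits together with the neck solutions to form a continuous, piecewise $C^1$ solution of (\ref{problem}). The latter is smooth by elliptic regularity.

Conversely, a solution of (\ref{problem}) which is $C^1$-close to $\tilde u$ is $C^{3/2}$-close to it on $\Sigma$, by interior estimates. It satisfies the reduced equation by Proposition~\ref{prop:neck}~(iv). For the same reason, restriction to $\Sigma$ identifies the kernels of the two linearizations.

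\paragraph{Step 2. Existence and uniqueness.}
The reduced linearization at $(u_0,v_0)$ is thus injective. We show that it is surjective. The discarded Fourier modes can be prescribed freely while keeping $\Pi\xi=0$, so it suffices to reach right hand sides whose boundary component is zero.

Extend the given $C^{1/2}$ form on $\Sigma$ by zero, and solve the linearized problem on $C_{p_0}$ in $W^{1,4}$. The solution is $C^{3/2}$ up to $\del\Sigma$ from both sides. Indeed, the Cauchy transform of a $C^{1/2}$ function on a smoothly bounded domain has this property, and $W^{1,4}\subset C^{1/2}$. On the necks the solution satisfies the linearization of (\ref{neck}), so by Proposition~\ref{prop:neck}~(iv) it satisfies the linearized boundary condition. This proves surjectivity.

The implicit function theorem now gives a locally unique solution of the reduced equation, of class $C^k$ in $(p,\boldsymbol\lambda)$. By Proposition~\ref{prop:neck}~(i), the resulting map and its fiberwise derivative are continuous on the total space. This proves the existence and uniqueness asserted in the theorem.

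For $p$ near $p_0$ the reduced linearization stays bijective, so the linearization on $C_p$ is injective. Its index does not depend on $p$, by Riemann--Roch. Hence these solutions are nondegenerate.

\paragraph{Step 3. Differentiability.}
By uniqueness, the germ at $p_0$ of the family of solutions depends neither on $k$ nor on the size of the necks. The function $v$ is of class $C^k_\ell$ at $p_0$. The map $u$ is of class $C^k_\ell$ at the nodes of $C_{p_0}$, by Proposition~\ref{prop:neck}~(ii). Any other point of $C_{p_0}$ lies in the interior of $\Sigma$ once the necks are small. There elliptic regularity with parameters shows that $u$ is jointly $C^k$ in the point and in $(p,\boldsymbol\lambda)$.

So the family is of class $C^k_\ell$ along $C_{p_0}$, for every $k$. Since the nearby solutions are nondegenerate, the same argument applies with $p_0$ replaced by any nearby point. By uniqueness it yields the same family, which is therefore $\ell$-smooth. $\Box$

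\subsection{The logarithmic term}

The following is Theorem~C~(ii). We compare maps on $N_t$ and $N_0$ by means of the coordinate $x$ near the first branch, and $y$ near the second.

\begin{prop}
Let $u_i:N_{t_i}\to X$ be $J$-holomorphic maps, with $0\neq t_i\to0$, which converge uniformly to $u_0:N_0\to X$. Suppose that the Nijenhuis tensor is non-zero on the tangent vectors $a,b$ of the two branches of $u_0$ at the node. Then there are a compact set $\Omega\subset N_0\setminus\{0\}$ and $c>0$ such that
$$\sup_\Omega\,\mathop{\rm dist}(u_i,u_0)\geq c\,\bigl|t_i\log|t_i|\bigr|\qquad\text{for large $i$}\,.$$
\end{prop}
\begin{pf}
Center the target coordinates at the image of the node, and shrink the neck so that Proposition~\ref{prop:neck} applies with $f=0$. Let $\Omega$ be a compact neighborhood of the two new boundary circles. Put $U=u(\Pi u_0)\in\FF^d$ and $t=re^{i\theta}$. By the definition of $\FF$,
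$$U(x,t/x)=u_0(x,0)+(r\log r)\,w_1(x)+O(r)$$
in $C^1$ on compact subsets of $0<|x|\leq1$. Similarly we obtain $w_2(y)$ on the other branch. The functions $w_1,w_2$ depend continuously on $\theta$, extend continuously to $0$, and satisfy the linearized Cauchy--Riemann equation.

Suppose the conclusion fails. Along a subsequence $\theta$ converges, and the distance on $\Omega$ is $o(r|\log r|)$. By interior estimates, $u_i-u_0$ is $o(r|\log r|)$ in $C^{3/2}$ on the boundary circles. Since $u_i=u(\Pi u_i)$ on $N_{t_i}$, the same is true of $U|_{N_{t_i}}-u_0$. So, for the limiting $\theta$, the functions $w_1,w_2$ vanish on the boundary. By unique continuation they vanish identically.

On the other hand, the linear part of $U$ is $ax+by$. Write the logarithmic terms of degree two in $U$ as
$$\alpha_1\bar\ell_1+\alpha_2\bar\ell_2+\alpha_1'\ell_1+\alpha_2'\ell_2\,.$$
Then $w_1(0)=e^{-i\theta}\alpha_2+e^{i\theta}\alpha_2'$ and $w_2(0)=e^{-i\theta}\alpha_1+e^{i\theta}\alpha_1'$. Let $A'(\bar u)$ be the part of the Taylor expansion of $A$ which is linear in $\bar u$. Comparing the coefficients of $xy$ and $\bar x\bar y$ in $\bar DU=A(U)\bar D\bar U$ gives
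$$\alpha_1'=\alpha_2'\,,\qquad \tfrac12(\alpha_1-\alpha_2)=A'(\bar b)\bar a-A'(\bar a)\bar b\,.$$
The last expression is the $(0,2)$-part of $d(du-A\,d\bar u)$ at the origin, evaluated on $(\bar a,\bar b)$. Up to a non-zero constant, this is the Nijenhuis tensor. Hence $w_1(0)\neq w_2(0)$, a contradiction.
\end{pf}

\begin{ex}
This already happens for conics in $\cc P^2$. In an affine chart, replace the $(1,0)$-form $du_1$ by $du_1-\chi\,\bar u_1\,d\bar u_2$, where $\chi$ is a small bump function with $\chi(0)\neq0$. The resulting $J$ is tame. The two coordinate axes form an unobstructed nodal $J$-holomorphic conic, and the Nijenhuis tensor is non-zero on their tangent vectors. So this conic can be smoothed, but no family of smoothings is differentiable in $t$ at $t=0$.
\end{ex}

\section{The derived moduli space}

\subsection{Representability}

We prove Theorem~C~(i) and Theorem~A. Both are local on the base.

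\subsubsection*{The charts}

Let $\sC\to B$ be versal, and $u_0$ a $J$-holomorphic map on the fiber over $b_0$. After shrinking $B$, extend $u_0$ to a smooth map $\tilde u:\sC\to X$. Let $\Phi$ be as in Section~\ref{sec:germs}, and let $L$ be its linearization at $u_0$.

Forms supported away from the nodes are dense in $L^4$. So there is a linear map $e$ from some $\rr^r$ to the smooth $\tilde u^\ast TX$-valued forms on $\sC$ vanishing near the nodes, such that $L-e$ is surjective over $b_0$. Choose sections $z_1,\ldots,z_l$ avoiding the nodes, and an $\rr^m$-valued function $\pi(\xi,v)$, linear in $v$ and the $\xi(z_i)$, which is bijective on $\ker(L-e)$.

Apply Theorem~\ref{ift}, with $P=B\times\rr^m$, to the equations
\begin{equation}\label{chart}
\Phi(\xi)=e(v)\,,\qquad\pi(\xi,v)=w\,.
\end{equation}
We obtain a neighborhood $V$ of $(b_0,0)$ and an $\ell$-smooth family of nondegenerate solutions $\xi=\xi(b,w)$, $v=\kappa(b,w)$.

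The zeros of $\kappa$ give $J$-holomorphic maps, and distinct zeros give distinct maps because $w=\pi(\xi,0)$. A $J$-holomorphic map on a nearby fiber which is uniformly close to $\tilde u$ is also $C^1$-close to it, by interior estimates on the necks and on their complement. So it occurs in this family. The same holds near every other zero. Thus $\kappa^{-1}(0)$ is an open subset of the space of $J$-holomorphic maps, with the topology of uniform convergence. This proves the first assertion of Theorem~C~(i).

Now let $T\to B$ define a logarithmic family $C$. The pullback $\kappa_T$ of $\kappa$ to $T\times_BV\subset T\times\rr^m$ is smooth. By Example~\ref{point} we have a morphism $\sZ(\kappa_T)\to\Hol_T(C,X)$.

\begin{thm}\label{open}
The morphism $\sZ(\kappa_T)\to\Hol_T(C,X)$ is an open embedding.
\end{thm}
\begin{pf}
Let $(o,w_1)$ be a zero of $\kappa_T$, and $u_1$ the corresponding map. Let $Y$ and $G$ be the presheaves on $\mathbf G$ associated with $u_1$. Write $\underline\rr^m$ and $\underline\rr^r$ for the presheaves of germs of smooth functions taking the value $w_1$, respectively $0$, at the base point.

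\paragraph{Claim.} The natural transformation
\begin{equation}\label{bij}
Y\times\underline\rr^r\longrightarrow G\times\underline\rr^m\,,\qquad(\xi,v)\longmapsto\bigl(\Phi(\xi)-e(v),\ \pi(\xi,v)\bigr)
\end{equation}
is an isomorphism.

Indeed, given germs $\eta$ and $w$ over $T\times\rr^j$, the equations $\Phi(\xi)=e(v)+\eta$ and $\pi(\xi,v)=w$ are of the form (\ref{problem}). Over the base point they have the nondegenerate solution $(u_1,0)$. By Theorem~\ref{ift} this solution extends to a unique $\ell$-smooth germ. Its component $v$ is smooth because the family is logarithmic. This proves the claim.

Consider the commutative diagram
$$\xymatrix@C=5pc{
\underline\rr^m\ar[r]^-{(\xi,\kappa)}\ar[d]_\kappa & Y\times\underline\rr^r\ar[r]^-{\rm pr}\ar[d]^{(\Phi-e,\ \rm pr)} & Y\ar[d]^\Phi\\
\underline\rr^r\ar[r]^-{(0,\,\rm id)} & G\times\underline\rr^r\ar[r]^-{\eta+e(v)} & G\rlap{\,.}}$$
By (\ref{bij}), the middle column is a map $G\times\underline\rr^m\to G\times\underline\rr^r$ over $G$, and the left column is its restriction to $0\in G$. After the shear $(\eta,v)\mapsto(\eta+e(v),v)$, the middle column is the product of the right column with the identity of $\underline\rr^r$.

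Let $(\sS,p)$ be any pointed derived manifold over $(T,o)$. Since $\Theta$ preserves finite products, it follows that the homotopy fibers over $0$ of the three columns are equivalent after applying $\Theta$. On the left we get the space of germs $(\sS,p)\to\sZ(\kappa_T)$ at $(o,w_1)$. On the right, by Proposition~\ref{germs}, we get the space of germs $(\sS,p)\to\Hol_T(C,X)$ with underlying map $u_1$. The outer rectangle induces the given morphism.

So on stalks our morphism is the inclusion of those components whose underlying map belongs to the chart. It is therefore a monomorphism. A morphism $\sS\to\Hol_T(C,X)$ factors through it near every point whose underlying map belongs to the chart. Hence these points form an open subset of $\sS$, and this subset represents the pullback.
\end{pf}

Every $J$-holomorphic map lies in a chart, so $\Hol_T(C,X)$ has an open cover by quasi-smooth derived manifolds. Its underlying space carries the topology of uniform convergence. It is Hausdorff and second countable, since taking graphs embeds it in the space of compact subsets of $C\times X$.

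For a smooth map $T'\to T$, pulling back $\ell$-smooth maps and forms gives a morphism
$$T'\times_T\Hol_T(C,X)\longrightarrow\Hol_{T'}(T'\times_TC,X)\,.$$
It is bijective on underlying maps, and in each chart it is the canonical equivalence $T'\times_T\sZ(\kappa_T)\simeq\sZ(\kappa_{T'})$. This completes the proof of Theorems~A and~C.

\subsection{Stable maps}

For a gluing parameter $t$ near $0$, put
$$\hat t=\frac{t}{|t|\,\log(-\log|t|)}\,,\qquad\text{so that}\qquad t=\frac{\hat t}{|\hat t|}\exp\bigl(-e^{1/|\hat t|}\bigr)\,.$$
Up to normalization, this is the exponential profile of \cite{HWZ}. Both $t$ and $t\log|t|$ are smooth functions of $\hat t$. Multiplying $t$ by a unit $c$ replaces $\hat t$ by
$$\frac{c}{|c|}\cdot\frac{\hat t}{1+|\hat t|\log\bigl(1-e^{-1/|\hat t|}\log|c|\bigr)}\,,$$
which is smooth in $(\hat t,c)$.

So the smooth families of $n$-pointed connected nodal curves of genus $g$ on which all the $\hat t$ are smooth form a well-defined stack $\MM^{\exp}_{g,n}$. It is a differentiable stack: the bases of versal families, with $\hat t$ as a coordinate in place of $t$, form an atlas. All of its families are logarithmic.

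By Theorem~A and descent \cite[Section~6.1.3]{Lur}, the derived manifolds $\Hol_T(C,X)$ are the pullbacks of a single derived stack $\Hol_{g,n}(X)\to\MM^{\exp}_{g,n}$. We let $\Mbar_{g,n}(X,J,\beta)$ be the substack on which the underlying maps are stable and of class $\beta$.

\begin{trivlist}\item[]{\sc Proof of Theorem B.}
Let $u_0:C_0\to X$ be stable. On each unstable component, $u_0$ is non-constant, hence an immersion outside a finite set. So we can choose further marked points $z_1,\ldots,z_l$ which make $C_0$ stable, and submanifolds $X_i\subset X$ of codimension two which $u_0$ meets transversally at $z_i$. Let $T\to\MM^{\exp}_{g,n+l}$ be an \'etale chart at the stabilized curve, with family $C$. Let $\sZ$ be the open subset of
$$\Hol_T(C,X)\times_{X^l}(X_1\times\ldots\times X_l)$$
on which the maps have class $\beta$ and are transversal to $X_i$ at $z_i$. This is a quasi-smooth derived manifold. Its virtual dimension is
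$$(6g-6+2n+2l)+\bigl(2d(1-g)+2c_1(\beta)\bigr)-2l\,,$$
as asserted. Its points remain stable when the $z_i$ are forgotten, because they are non-constant on every component containing a $z_i$.

The forgetful morphism $\sZ\to\Hol_{g,n}(X)$ is \'etale. To see this, pull it back to a derived manifold $\sS$, with curve $C'_\sS$ and map $u$. The pullback is \'etale over the derived manifold of $l$-tuples of smooth points $z_i$ in the fibers of $C'_\sS$ at which $u$ meets $X_i$ transversally. The tangent complex of the latter, relative to $\sS$, is the sum of the complexes $T_{z_i}C'\to TX/TX_i$. These are acyclic, so the inverse function theorem for derived manifolds applies.

The images of the various $\sZ$ are thus open, and their union is $\Mbar_{g,n}(X,J,\beta)$. The charts carry the topology of uniform convergence on the fibers of versal families. So the underlying topological stack is the usual stack of stable maps with the Gromov topology. For closed $X$ and tame $J$, this stack is compact and has proper diagonal; see \cite{FO,HWZ}. $\Box$
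\end{trivlist}

\subsection{Further remarks}

Identities between moduli spaces can now be checked on the functor. For example, the splitting property of Gromov--Witten theory holds as an equivalence of derived manifolds.

\begin{cor}
Let $C\to T$ be obtained from a logarithmic family $C'\to T$ by identifying two disjoint sections which avoid the nodes. Then
$$\Hol_T(C,X)\simeq\Hol_T(C',X)\times_{X\times X}X\,.$$
\end{cor}
\begin{pf}
Restriction to $C'$ defines a morphism, which is bijective on underlying maps. We compare germs by Proposition~\ref{germs}. At the new node, $t$, $\ell_1$ and $\ell_2$ vanish identically. So the presheaves $G$ for $C$ and $C'$ coincide, by (\ref{forms}). The presheaf $Y$ for $C'$ is the product of the one for $C$ with the presheaf of germs of $\rr^{2d}$-valued functions, the second factor being the difference of the values at the two sections. The fibered product on the right takes the homotopy fiber over $0$ in this factor, and $\Theta$ preserves products.
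\end{pf}

\begin{rmk}
The structure $J$ may depend smoothly on the point of the base. This only adds a parameter to the matrix $A$ in (\ref{neck}), and the proofs are unchanged.
\end{rmk}

\begin{rmk}
We have treated closed curves only. Lagrangian boundary conditions and broken Floer trajectories require derived manifolds with corners, and in the Floer case the exponents on a neck need not be integers. We also have not compared $\Mbar_{g,n}(X,J,\beta)$ with the polyfold of \cite{HWZ}, or with the log smooth formulation outlined in \cite{Par}.
\end{rmk}

\appendix

\section{Function spaces on the neck}\label{app}

We keep the notation of Section~\ref{sec:neck}, and fix an integer $K\geq2$. A function in our spaces will have three parts: an expansion at the node, expansions in $t$ along the two branches, and a remainder of high order in $t$.

\subsection{The spaces}

A {\em monomial} is a product of the functions $x,y,\ell_1,\ell_2$ and their conjugates. Thus it has the form
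$$\mu=x^a\bar x^by^{a'}\bar y^{b'}(\log|x|)^i(\log|y|)^{i'}\,,\qquad i+i'\leq\min(a,a')+\min(b,b')\,.$$
Its {\em degree} is $a+b+a'+b'$. Let $Q$ be the span of the monomials of degree less than $2K$.

Fix $a,b,a',b'$, and let $j_0=\min(a,a')+\min(b,b')$. On the corresponding polynomials of degree at most $j_0$ in $L_1=\log|x|$ and $L_2=\log|y|$, the operator $\bar D$ acts as
$$b-b'+\tfrac12(\del/\del L_1-\del/\del L_2)\,.$$
This is bijective if $b\neq b'$. If $b=b'$, its image consists of the polynomials of degree less than $j_0$. It follows that, in the algebra spanned by all monomials,
\begin{equation}\label{ideal}
\text{the image of $\bar D$ is the ideal }(\bar x,\bar y,t)\,.
\end{equation}
This is why no further logarithms appear.

A {\em base monomial} is a product $\tau=t^a\bar t^b(\log|t|)^i$, $i\leq a+b$, of the functions $t,\bar t,\lambda,\bar\lambda$. We put
$$\ord\tau=a+b\,,\qquad\delta(\tau)=2K-2\ord\tau-\tfrac12\,,\qquad\gamma=K-\tfrac13\,.$$

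Let $\zeta$ be a smooth radial function on the disc, equal to $1$ for $|x|\leq e^{-2}$ and to $0$ for $|x|\geq e^{-1}$. Let $\sW$ consist of the real and imaginary parts of the vector fields
$$\zeta(x)\zeta(y)D\,,\qquad\zeta(y)\,y\del_y+(1-\zeta(y))\,x\del_x$$
on $N\setminus N_0$. The first is tangent to the fibers, and the second lifts $t\del_t$. Both annihilate $x$ near $|x|=1$, and $y$ near $|y|=1$. By a {\em word} we mean a composition of at most $K$ vector fields. Define the following Banach spaces.
\begin{items}
\item $R$ consists of the functions $f$ on $N\setminus N_0$ such that, for all words $w$ in $\sW$, the function $wf$ is continuous and is bounded in $C^{1/2}(N_t)$ uniformly in $t$.
\item $R'$ consists of the $f\in R$ with $Df,\bar Df\in\rho^{1/2}R$.
\item For $j=0,1$, the space $E^j_x$ consists of the functions $g$ on the half cylinder $0<|x|\leq1$ such that $wg$ is bounded in $C^{j+1/2}$, for all words $w$ in the real and imaginary parts of $\zeta(x)\,x\del_x$. The space $E^j_y$ is defined likewise.
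\end{items}
The spaces $R$, $E_x^0$ and $E_y^0$ are Banach algebras, and the last two embed in $R$. Put
$$M^j=\bigoplus_{\ord\tau<K}\Bigl(\tau\,|x|^{\delta(\tau)}E^j_x\ \oplus\ \tau\,|y|^{\delta(\tau)}E^j_y\Bigr)\,,$$
and
$$\BB=Q\oplus M^0\oplus|t|^\gamma R\,,\qquad\FF=Q\oplus M^1\oplus|t|^\gamma R'\,,\qquad\GG=\bar DQ\oplus M^0\oplus|t|^\gamma\rho^{1/2}R\,.$$

These sums are direct as spaces of functions. Indeed, suppose an element vanishes. Where $|x|$ and $|y|$ are comparable, all summands except $Q$ are $O(\rho^{2K-2/3})$, so the component in $Q$ is zero. Now fix $x$ and let $t\to0$. The $y$-terms and the remainder are $O(|t|^\gamma)$, and $\gamma>K-1$, so the $x$-terms are zero. By symmetry, so are the $y$-terms.

The spaces $\BB$ and $\FF$ are closed under conjugation, $\GG\subset\BB$, and $\bar D:\FF\to\GG$ is bounded. Taylor expansion shows that $\tau H\subset\FF$ for $\ord\tau<K$.

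\begin{lem}\label{algebra}
$\BB$ is a Banach algebra, and $\GG$ is a Banach module over it.
\end{lem}
\begin{pf}
We have $\BB\subset R$ and $\GG\subset\rho^{1/2}R$, which settles all products involving a remainder. Next, $\rho^{1/2}\geq|t|^{1/4}$ and $\gamma+\frac14<K$. So a product of monomials and weights which is bounded by $|t|^K$ times a power of $|\log|t||$ belongs to $|t|^\gamma\rho^{1/2}R$. Call such a product {\em negligible}. Note that $\delta(\tau)\geq K-\ord\tau$ for $\ord\tau<K$.

Substituting $y=t/x$ writes a monomial $\mu$ as a linear combination of terms
\begin{equation}\label{subst}
\tau'\,x^{a-a'}\bar x^{b-b'}(\log|x|)^{i''}\,,\qquad\ord\tau'=j:=a'+b'\,.
\end{equation}
If $j=0$ there are no logarithms. We distinguish three cases.

{\bf Case 1.} {\em Two monomials.} If their product $\mu$ has degree less than $2K$, it lies in $Q$. By (\ref{ideal}), multiplication by a monomial preserves $\bar DQ$ in these degrees. Otherwise assume, by symmetry, that $j\leq a+b$. If $j\geq K$, then $\mu$ is negligible. If $j<K$, the power of $|x|$ in (\ref{subst}) is at least $2K-2j>\delta(\tau')$, so $\mu\in M^0$.

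{\bf Case 2.} {\em A monomial $\mu$ and a term $\tau|x|^{\delta(\tau)}g(x)$.} If $\ord\tau+j\geq K$, the product is negligible, because $|x|^{\delta(\tau)}|y|^j\leq|t|^{K-\ord\tau}$. Otherwise use (\ref{subst}). The power of $|x|$ is at least $\delta(\tau)-j$, which equals $\delta(\tau\tau')$ if $j=0$, and exceeds it if $j>0$. So the product lies in $M^0$.

{\bf Case 3.} {\em Two terms of $M^0$, with base monomials $\tau,\tau'$.} If both are $x$-terms, their product is an $x$-term for $\tau\tau'$, or is negligible if $\ord(\tau\tau')\geq K$. If one is an $x$-term and the other a $y$-term, the product is negligible, since $\ord\tau+\ord\tau'+\min(\delta(\tau),\delta(\tau'))\geq K$.
\end{pf}

\begin{lem}\label{calculus}
Given $j$ and $k$, there is $k'$ such that $(f,u)\mapsto f(u)\in\BB$ is a $C^k$ map. Here $u$ runs over $j$-tuples of real elements of $\BB$, and $f$ over the $C^{k'}$ functions on $\rr^j$ supported in a fixed ball.
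\end{lem}
\begin{pf}
Let $u\in\BB$ be real. Order the summands of $\BB$ as follows: first $Q$, then those of $M^0$ by increasing $\ord\tau$, then the remainder. By the preceding proof, multiplication by $u$ is block triangular. Its diagonal block on $Q$ is the real number $u(0,0)$ plus a nilpotent operator. The other diagonal blocks are multiplication by the real functions $u(x,0)\in E^0_x$, $u(0,y)\in E_y^0$ and $u\in R$.

By the chain rule, the one-parameter group generated by $i$ times each diagonal block grows at most polynomially. Applying Duhamel's formula once for each block gives
$$\|e^{i\sigma u}\|_\BB\leq c\,(1+|\sigma|)^{c'}\,,\qquad\sigma\in\rr\,,$$
with $c'$ depending only on $K$, and $c$ uniform for $u$ in a bounded set. For a tuple $u$, Fourier inversion gives $f(u)=\int\hat f(\sigma)e^{i\sigma\cdot u}\,d\sigma$. If $k'$ is large, this integral and its derivatives in $u$ of order at most $k+1$ converge absolutely in $\BB$.
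\end{pf}

\begin{lem}\label{embed}
Let $u\in\FF$.
\begin{items}
\item The functions $u$, $Du$ and $\bar Du$ extend continuously to $N$.
\item The restriction of $u$ to $\del N_t$ has the form $\sum_{\ord\tau<K}\tau\,u_\tau+r(t)$, with $u_\tau\in C^{3/2}(S^1\sqcup S^1)$. The derivatives of $r$ of order at most $K$ under $t\del_t$ and $\bar t\del_{\bar t}$ are $O(|t|^\gamma)$ in $C^{3/2}$.
\item If $K=2k+2$, this restriction is a $C^k$ function of $(t,\lambda)$, and on $|x|,|y|<e^{-2}$ the function $u$ is a $C^k$ function of $(x,y,\ell_1,\ell_2)$.
\end{items}
All these representations are bounded linear functions of $u$.
\end{lem}
\begin{pf}
Elements of $\BB$ extend continuously to $N$, which gives (i). On $|x|=1$, a monomial is a base monomial times a fixed function of $x$, by (\ref{subst}). There the $y$-terms of $M^1$ are $O(|t|^K)$, together with their derivatives, and the fields in $\sW$ differentiate only in $t$. This gives (ii). Since $\gamma>k$, the function $r$ is $C^k$ in $t$, also at $t=0$.

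On $|x|,|y|<e^{-2}$, the fields in $\sW$ span $x\del_x$, $y\del_y$ and their conjugates. If $\ord\tau\leq k$, then $\delta(\tau)>k$, so $|x|^{\delta(\tau)}g(x)$ is $C^k$, while $\tau$ is a polynomial in $xy$, $\ell_1+\ell_2$ and their conjugates. The terms with $\ord\tau>k$, and the remainder, are $O(|xy|^{k+1/2})$ together with their derivatives under words in $\sW$. So they are $C^k$ functions of $(x,y)$.
\end{pf}

\subsection{The linear equation}

\begin{lem}\label{fiber}
Put $\|u\|_t=\sup|u|+\|\rho^{-1/2}du\|_{C^{1/2}(N_t)}$. For $h\in H$ and $f\in\rho^{1/2}C^{1/2}(N_t)$, the problem $\bar Du=f$, $\Pi u=h$ has a unique continuous solution on $N_t$ with $\|u\|_t<\infty$. It satisfies
$$\|u\|_t\leq c\,\bigl(\|\rho^{-1/2}f\|_{C^{1/2}}+\|h\|\bigr)\,,$$
with $c$ independent of $t$.
\end{lem}
\begin{pf}
Write $x=e^{-s-i\phi}$, so that $\bar D=-\frac12(\del_s+i\del_\phi)$. Extend $f$ to the infinite cylinder, with support within distance $1$ of $N_t$. The mean of $f$ over circles can be integrated in $s$, and the result is bounded since $\int\rho^{1/2}\,ds$ is bounded independently of $t$.

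On the other Fourier modes, $\bar D$ is inverted by convolution with a locally integrable kernel which is $O(e^{-|s|})$ at infinity. This preserves the bound $O(\rho^{1/2})$, because $|\del_s\log\rho^{1/2}|\leq\frac12$. Schauder estimates now give a solution of $\bar Du=f$ satisfying the required bound. For $t=0$ we treat the two branches separately, and add a constant on one of them so that the values at the node agree.

Finally add $h-\Pi u$. The operator $\Pi$ is bounded on $C^{3/2}$, and elements of $H$ have derivative $O(\rho)$. Uniqueness follows from the Laurent expansion.
\end{pf}

\begin{prop}\label{inverse}
There is a bounded operator $S:\GG\to\FF$ such that $\bar DSf=f$, and $\Pi Sf=0$ on every fiber.
\end{prop}
\begin{pf}
We define $Sf$ fiberwise by Lemma~\ref{fiber}, and show that it lies in $\FF$.

First let $f\in|t|^\gamma\rho^{1/2}R$. We allow boundary data $h(t)$ satisfying the bounds on $r$ in Lemma~\ref{embed}~(ii). The flow of a field $w\in\sW$ maps fibers to fibers, preserves the coordinates on the boundary circles, and distorts $|t|$ and $\rho$ by bounded factors. The commutator $[\bar D,w]$ is tangent to the fibers, and its coefficients have bounded derivatives. Applying Lemma~\ref{fiber} to difference quotients along the flow, we see that $wu$ exists and solves
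$$\bar D(wu)=wf+[\bar D,w]u\,,\qquad\Pi(wu)=wh\,.$$
By induction on the length, $\|wu\|_t=O(|t|^\gamma)$ for every word $w$. Hence $u\in|t|^\gamma R'$.

Next let $f\in\bar DQ\oplus M^0$. There is $u\in Q\oplus M^1$, depending linearly and boundedly on $f$, with $\bar Du=f$. On $\bar DQ$ this is clear. On $M^0$ we use that $\bar D\tau=0$ and that $\delta=\delta(\tau)$ is not an integer. The operator $\bar D$ on the infinite cylinder is then invertible from $|x|^\delta C^{3/2}$ to $|x|^\delta C^{1/2}$. Extending across $|x|=1$ and applying the same commutator argument gives a right inverse $|x|^\delta E^0_x\to|x|^\delta E_x^1$.

By Lemma~\ref{embed}~(ii), $\Pi u=\sum\tau h_\tau+h(t)$, with $h_\tau\in H$ and $h(t)$ as above. The holomorphic functions $\tau h_\tau$ belong to $\FF$. So does the fiberwise holomorphic function $h(t)$, by the first part of the proof. Therefore $Sf=u-\sum\tau h_\tau-h(t)$ belongs to $\FF$.
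\end{pf}

\end{document}
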